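\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\sF}{\mathsf F}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\sW}{\mathsf W}
\newcommand{\sk}{\mathsf k}
\newcommand{\sd}{\mathsf d}
\newcommand{\su}{\mathsf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\tri}{|\!|\!|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

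\title{Quantum diffusion of the random Schr\"odinger evolution\\ up to stretched exponential times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on $\R^d$, $d\ge2$, with a Poisson random potential and a small coupling constant $\lambda$. Erd\H os, Salmhofer and Yau derived the heat equation for the averaged Wigner distribution at times $\lambda^{-2-\kappa}$, for $d\ge3$ and small $\kappa$. We obtain the same limit for every $\kappa>0$ if the charges have all moments, and for $\kappa<2d-2$ under their hypotheses. If the charges and the single site profile have stretched exponential tails, the limit holds up to times $\exp(\lambda^{-c})$. The convergence takes place in probability and needs no time average. The proof inserts the obstacles one at a time and follows the resolvent by matrix martingale estimates.
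\end{abstract}

\noindent{\bf AMS Subject Classification:} 60J65, 82B44, 82C10, 82C44

\section{Introduction}

A quantum particle among weak static impurities should forget its direction after a time of order $\lambda^{-2}$, and then diffuse. Erd\H os, Salmhofer and Yau \cite{ESY1,ESY2} proved this in the continuum for times that exceed $\lambda^{-2}$ by a small power of $1/\lambda$. Our aim is to remove the restriction on this power.

The Hamiltonian acts on $L^2(\R^d)$ and is given by
\begin{equation}\label{H}
H=e(p)+\lambda V,\qquad e(p)=\tfrac12p^2,\quad p=-i\nabla,\qquad V(x)=\sum_jv_jB(x-y_j).
\end{equation}
The points $y_j$ form a Poisson process of unit density. The charges $v_j$ are real, i.i.d.\ and independent of the points, with $\E v=0$ and $\E v^2=1$. The profile $B$ is a real radial Schwartz function with $0\in\operatorname{supp}\hat B$, where $\hat B(p)=\int e^{-ip\cdot x}B(x)dx$. We always assume $\E|v|^{2d}<\infty$. Then $|V(x)|\le C_\omega\la x\ra$ almost surely by the Borel--Cantelli lemma, and $H$ is essentially self-adjoint on $C_c^\infty$ \cite[Theorem X.38]{RS}.

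The Wigner distribution and its rescaling are
\[
W_\psi(x,p)=(2\pi)^{-d}\int e^{-ip\cdot y}\psi(x+\tfrac y2)\overline{\psi(x-\tfrac y2)}\,dy,\qquad
W^\e_\psi(X,p)=\e^{-d}W_\psi(X/\e,p).
\]
On the sphere $\Sigma_E=\{e(p)=E\}$ we use the measure $d\varrho_E=\pi(2\pi)^{-d}\delta(e(p)-E)dp$, and $\la\cdot\ra_E$ is the normalized average. Define
\[
\sS g(p)=\int|\hat B(p-p')|^2g(p')\,d\varrho_E(p'),\qquad \gamma=\sS1,\qquad \mathsf L_E=2(\sS-\gamma).
\]
The number $\gamma$ depends only on $E$, and $\mathsf L_E$ is the Boltzmann generator. It has a spectral gap (Appendix \ref{A}). The diffusion constant is
\[
D_E=\tfrac1d\big\la p\cdot(-\mathsf L_E)^{-1}p\big\ra_E .
\]
Given $\psi_0$, let $F(T,X,E)$ solve
\[
\partial_TF=D_E\Delta_XF,\qquad F(0,X,E)=(2\pi)^{-d}\la|\hat\psi_0|^2\ra_E\,\delta(X).
\]

\begin{theorem}\label{main}
Let $d\ge2$, let $t=t(\lambda)$ satisfy $\lambda^2t\to\infty$, and put $\e=\lambda t^{-1/2}$. Assume one of the following.
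\begin{itemize}
\item[(a)] $\E|v|^q<\infty$ for some $q\ge2d$, and $t\le\lambda^{-q'}$ for some $q'<q$.
\item[(b)] $\E\exp(|v|^\varsigma)<\infty$ and $|B(x)|+|\hat B(x)|\le C\exp(-|x|^\varsigma)$ for some $\varsigma>0$, and $t\le\exp(\lambda^{-c_0})$, where $c_0=c_0(d,\varsigma)>0$ is sufficiently small.
\end{itemize}
Let $\psi_0\in L^2(\R^d)$ and $\psi_s=e^{-isH}\psi_0$. Then for every Schwartz function $\cO$ and all $0<T_1<T_2$,
\[
\lim_{\lambda\to0}\ \sup_{T_1\le T\le T_2}\E\Big|\iint\cO(X,p)\big[W^\e_{\psi_{Tt}}(X,p)-F(T,X,e(p))\big]dX\,dp\Big|^2=0 .
\]
\end{theorem}

The scaling of \cite{ESY2} is $t=\lambda^{-2-\kappa}$, $\e=\lambda^{2+\kappa/2}$. That paper assumes $d\ge3$, $\E v^{2d}<\infty$ and $\E v^3=\E v^5=0$, and proves convergence in expectation, for $\kappa<1/500$ if $d=3$. Under the same assumptions (a) allows $\kappa<2d-2$, that is $\kappa<4$ if $d=3$. If all moments are finite, every $\kappa>0$ is allowed. Case (b) covers, for instance, a Gaussian profile with bounded or Gaussian charges. The value $T=0$ has to be excluded because $|\hat\psi_0|$ need not be radial.

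For $d=2$ localization is expected to set in when $\log t$ is of order $\lambda^{-2}$. Thus (b) has the predicted form, but our $c_0$ is far from $2$. For $d\ge3$ no upper limit on $t$ should be necessary, and we do not prove this. Our method excludes exceptional configurations from the whole region that the particle can reach, which is impossible if $\lambda$ is fixed and $t\to\infty$.

The Boltzmann limit at $t\sim\lambda^{-2}$ is due to Spohn \cite{Sp} and Erd\H os and Yau \cite{EY}. Hern\'andez \cite{He} gave another proof of diffusion in the continuum, for small $\kappa$ and including $d=2$. We know of no continuum result on longer time scales.

Much more is known on the lattice. Black, Drogin and Hern\'andez \cite{BDH} proved time averaged diffusive bounds for $\kappa<2/13$ in $d=2$ and $\kappa<2/9$ in $d=3$. For uniformly distributed potentials, preprints of OpenAI establish an interval of absolutely continuous spectrum at fixed weak disorder for $d\ge3$ \cite{OA1}, and pure point spectrum for $d=2$ \cite{OA2}. Building on \cite{OA1}, Yang and Yin \cite{YY} proved a local law and delocalization in polynomially large boxes for $d\ge3$. They also report work of Fu and Wang on the mean square displacement in that setting. Gao \cite{Gao} proposed a proof, relying on \cite{OA1}, of diffusion at fixed disorder on $\Z^3$ near the band edge. For two dimensional band matrices, Lai and Yang \cite{LY} obtained exponential lower bounds on the localization length. For a Schr\"odinger operator in $d=2$, continuum or discrete, we are not aware of an earlier diffusion result past $\kappa=2/13$.

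Several ideas below come from these works. Following the resolvent along a characteristic while the disorder is switched on goes back to \cite{vSW,DY,YauYin}. The role of the fourth moment of a row of the resolvent was recognized in \cite{BDH}, which develops the $T$-equation of \cite{EKYY}. The three quantities that close our argument correspond to those of \cite{OA1}, as explained in \cite{YY}: this fourth moment, the entrywise square of the resolvent, and the Dirichlet form supplied by the Ward identity. The self-consistent correction of \cite{OA1} appears in linearized form in Section \ref{sec:local}. A continuity estimate is used to remove the time average also in \cite{Gao}.

In the continuum an obstacle is not of rank one, the self-energy depends on the momentum, and the scattering is anisotropic. The equations therefore do not close on functions of the position. We work with a quadratic form on phase space observables and compare it with the resolvent of the Boltzmann operator. The norm is chosen so that errors are never amplified from one scale to the next. In $d=2$ this costs only powers of $\log t$. A separate argument shows that the momentum distribution is isotropic at each prescribed time.

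\section{Notations and structure of the proof}

\subsection{Parameters}

The pairing of $\cO$ with $W^\e_\psi$ is a quadratic form in $\psi$, bounded uniformly in $\e$. So we may assume $\hat\psi_0\in C_c^\infty(\R^d\setminus\{0\})$. Let $\nu$ be the spectral measure of $e(p)$ in the state $\psi_0$. Throughout, $I\subset(0,\infty)$ is a fixed compact interval, and $\lambda$ is small.

Put $b=1/(100d)$ in case (b), and $b=\min\{1/(100d),(q-q')/(4q)\}$ in case (a). Set
\[
\Lambda=\lambda^b,\qquad r=\Lambda^{-4},\qquad \ell=\lceil\Lambda^{-1/C_1}\rceil,\qquad L=\lceil t^{100}\rceil .
\]
We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le C\ell^{C'}Y$, where $C'$ depends only on $d$. Finitely many such exponents occur. We take $C_1=C_1(d)$ so large that every $\ell^{C'}$ is below $\Lambda^{-1/(100d)}$. Constants $C,c$ do not depend on $\lambda$.

A quantity is \emph{negligible} if it is $O(t^{-N})$ for every $N$. In case (b) we take $c_0<b\min(\varsigma,1)/(4C_1)$. Then in both cases $\log t=o(\ell)$, and $2^{-\ell^{1/4}}$ and the tails of $B$ and $\hat B$ beyond $\ell^{1/4}$ are negligible.

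Replace by zero all charges with $|v|>\Lambda^2/\lambda$. To restore the mean, also replace the charges of one sign by zero, independently and with a suitable small probability. The new charges $\tilde v$ satisfy
\begin{equation}\label{charges}
\E\tilde v=0,\quad \E\tilde v^2=1+O(\Lambda^2),\quad\lambda|\tilde v|\le\Lambda^2,\quad
\E|v-\tilde v|\le2\,\E|v|1(\lambda|v|>\Lambda^2).
\end{equation}
We omit the tilde until Appendix \ref{C}.

\subsection{The discretized model}

Let $\mathbb T=(\R/L\Z)^d$ and $\Gamma=(\ell^{-1}\Z/L\Z)^d$, so that $|\Gamma|\le e^\ell$. Momenta belong to $(2\pi/L)\Z^d$ modulo $2\pi\ell$. Fix a smooth even $2\pi$-periodic function $e_0$, equal to $p^2/2$ for $|p|\le1$ and at least $1/2$ on the rest of the period cell. Put $\tilde e(p)=\ell^2e_0(p/\ell)$ and $H_0=\tilde e(p)$.

For $y\in\mathbb T$ let $U_y=\{x\in\Gamma:|x-y|\le\ell\}$, and let $B_y$ be multiplication by $B(x-y)1_{U_y}(x)$. Until Appendix \ref{C}, $H$ denotes the real symmetric matrix
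\[
H=H_0+\lambda\sum_jv_jB_{y_j}\quad\text{on }\ell^2(\Gamma),
\]
built from the obstacles in $[-L/2,L/2)^d$. The initial state $\Psi_0$ is $\ell^{-d/2}$ times the periodization of $\psi_0$, restricted to $\Gamma$. We set $\Psi_s=e^{-isH}\Psi_0$.

For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_2$ the Hilbert--Schmidt norm and $\|\cdot\|_\infty$ the largest entry, and $\la A',A\ra=\tr A'^*A$. Let $\cH$ be the Hilbert space of matrices with $A_{xx'}=0$ for $|x-x'|>2\ell$, and let $\Pi$ be the orthogonal projection onto $\cH$. The map
\[
\cS(X)=\int_{\mathbb T}B_yXB_y\,dy
\]
multiplies $X_{xx'}$ by a bounded real even function of $x-x'$. Hence $\cS=\cS\Pi=\Pi\cS$ and $\|\cS(X)\|\prec\|X\|_\infty$.

We have $\cH=\bigoplus_\xi\cH_\xi$, where $\cH_\xi$ consists of the matrices $A=e^{i\xi\cdot x}a(p)$ in $\cH$. Here $a$ is a trigonometric polynomial. Call $\xi$ \emph{low} if $|\xi|\le\lambda^{3/2}$. Fix $E\in I$. On a low fibre define
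\[
\sF A=L^{d/2}a|_{\Sigma_E}\in L^2(\varrho_E),\qquad PA=\la a\ra_E\,e^{i\xi\cdot x},
\]
and let $\sF=0$ and $P=0$ on the other fibres. Put $Q=1-P$. Then $\|\sF\|,\|P\|\prec1$, and $\sF P=\sP\sF$, where $\sP$ is the projection onto the constants in $L^2(\varrho_E)$.

The self-energy is
\[
\theta=\int\frac{|\hat B(p-p')|^2}{e(p')-E-i0}\frac{dp'}{(2\pi)^d}\quad(p\in\Sigma_E),\qquad\im\theta=\gamma .
\]
For $z=E+i\eta$ put
\[
G=(H-z)^{-1},\quad M=(H_0-z-\lambda^2\theta)^{-1},\quad\cT A=\Pi(GAG^*),\quad
\sk=\big(\eta+\lambda^2(\gamma-\sS)+\tfrac i2\xi\cdot p\big)^{-1}.
\]
The operator $\sk$ acts on $L^2(\varrho_E)$ in the fibre $\xi$.

\subsection{Structure of the proof}

Theorem \ref{main} follows from three statements. In the first and the last, $\xi$ is a momentum of $\Gamma$ that depends on $\lambda$, and $a$ is a fixed Schwartz function.

\begin{theorem}[Discretization]\label{disc}
If $|\xi-\xi'|\le C/L$ and $\xi'\to0$, then
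\[
\la\psi_t,e^{i\xi'\cdot x}a(p)\psi_t\ra-\la\Psi_t,e^{i\xi\cdot x}a(p)\Psi_t\ra\to0\quad\text{in probability.}
\]
\end{theorem}

\begin{theorem}[Resolvent estimates]\label{res}
Let $E\in I$ and $t^{-10}\le\eta\le\lambda^2$. Outside an event of negligible probability, uniformly in $E$ and $\eta$,
\begin{gather}
\|G-M\|_\infty\le\Lambda,\qquad\|\cT-\sF^*\sk\sF\|\prec\Lambda^{1/2}\eta^{-1},\label{res1}\\
\eta L^{-d}\|[G,e^{i\xi\cdot x}]\|_2^2\le C\xi^2/(\lambda^2\eta)+O_\prec(\Lambda^{1/2})\quad\text{for all low }\xi.\label{res2}
\end{gather}
\end{theorem}

\begin{theorem}[Convergence to the heat equation]\label{heat}
If $\xi/\e\to\xi_0$, then in probability
\[
\la\Psi_t,e^{i\xi\cdot x}a(p)\Psi_t\ra\to\int\la a\ra_E\,e^{-D_E\xi_0^2}\,\nu(dE).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\cO(X,p)=\int e^{ik\cdot X}\check\cO(k,p)dk$. Then
\[
\iint\cO\,W^\e_\psi=\int\la\psi,e^{i\e k\cdot x}\check\cO(k,p+\e k/2)\psi\ra\,dk .
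\]
The integrand is bounded by an integrable function of $k$, and the shift $\e k/2$ can be dropped in the limit. It suffices to treat a sequence $\lambda\to0$ along which $T$ converges. Apply Theorems \ref{disc} and \ref{heat} with $Tt$ in place of $t$, adjusting $q'$ or $c_0$ slightly. This gives $\xi_0=k\lim\sqrt T$. Dominated convergence finishes the proof.
\end{proof}

Theorem \ref{res} is proved in Sections \ref{sec:stop}--\ref{sec:local}, Theorem \ref{heat} in Section \ref{sec:heat}, and Theorem \ref{disc} in Appendix \ref{C}.

\section{The flow and the stopping rule}\label{sec:stop}

\subsection{The flow}

Give the obstacles independent uniform labels in $[0,1]$. They then form a Poisson process with intensity $ds\dm$, where $d\mathfrak m=dy\,\mathbf P(dv)$. Let $H_s$ contain the obstacles with label at most $s$, and put
\[
z_s=z+(1-s)\lambda^2\theta,\qquad\eta_s=\im z_s,\qquad G_s=(H_s-z_s)^{-1}.
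\]
Thus $G_0=M$, $G_1=G$ and $G_s^T=G_s$. Since $\dot\eta_s=-\lambda^2\gamma$ and $\eta_s\le C\lambda^2$, we have
\begin{equation}\label{int}
\int_0^1\frac{\lambda^2}{\eta_s}ds\prec1,\qquad\int_0^s\frac{\lambda^2}{\eta_{s'}^{1+j}}ds'\le C_j\eta_s^{-j}\quad(j>0),\qquad r^{d+2}\eta_s\le\Lambda^4 .
\end{equation}
Define $\cT_sA=\Pi(G_sAG_s^*)$ and $\cT_s^+A=\Pi(G_sAG_s)$. Their deterministic companions are
\[
\sk_s=\big(\eta_s+s\lambda^2(\gamma-\sS)+\tfrac i2\xi\cdot p\big)^{-1},\qquad\sd_s=\sk_s-\eta_s^{-1}\sP,\qquad\bar\cD_s=\sF^*\sd_s\sF .
\]

We next subtract from $\cT_s$ the part that is fixed by conservation of mass. For $A,A'\in\cH$ write
\[
f=PA,\quad A_1=QA,\quad g=PA',\quad A_1'=QA',\quad C_f=[G_s,f].
\]
Note that $f$ and $g$ are diagonal. Define an operator $\cD_s$ on $\cH$ by
\begin{equation}\label{D}
\la A',\cD_sA\ra=\la A_1'G_s,G_sA_1\ra+\la A_1'G_s,C_f\ra-\la C_g,G_sA_1\ra-\tfrac12\la C_g,C_f\ra .
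\end{equation}
The Ward identity $G_sG_s^*=G_s^*G_s=\eta_s^{-1}\im G_s$ and the symmetry of $G_s$ give
\begin{equation}\label{TD}
\la A',(\cT_s-\cD_s)A\ra=\eta_s^{-1}\big[\tr(A'^*f\im G_s)+\tr(g^*\im G_s\,A_1)\big].
\end{equation}

\subsection{The weighted norm}

Put $\alpha_s=\eta_s/\lambda^2$, $\mu=\min(1,|\xi|/\lambda^2)$ and
\[
\omega_s(\xi)^2=\frac{\mu^2}{\alpha_s+\mu^2}\asymp\min\Big(1,\frac{\xi^2}{\lambda^2\eta_s}\Big),\qquad
|A|_s^2=\sum_\xi\omega_s(\xi)^2\|PA_\xi\|_2^2+\|QA\|_2^2 .
\]
This seminorm increases with $s$ and vanishes only on multiples of the identity. For an operator $\mathcal X$ on $\cH$ let
\[
\tri\mathcal X\tri_s=\sup\{|\la A',\mathcal XA\ra|:|A|_s,|A'|_s\le1\}.
\]
Since $|A|_s\prec\|A\|_2$, we have $\|\mathcal XA\|_2\prec\tri\mathcal X\tri_s|A|_s$.

If $f\in P\cH$ and $|f|_s\le1$, then
\begin{gather}
\|f(\cdot+x)-f\|_2\le C\lambda|x|,\label{f1}\\
f=\text{const}+f_1+f_2,\qquad\|f_1\|_2\le C,\qquad\|f_2\|_\infty\prec\lambda\eta_s^{1/2}.\label{f2}
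\end{gather}
The first bound holds because $|\xi|\le C\lambda\omega_s(\xi)$ for low $\xi$. For the second, let $f_2$ contain the modes $0<|\xi|\le\lambda\eta_s^{1/2}$. Then apply the Schwarz inequality and $L^{-d}\sum_{0<|\xi|\le1}|\xi|^{-2}\le C\log L$, which holds for $d\ge2$.

The next two lemmas are deterministic. They are proved in Appendices \ref{A} and \ref{B}.

\begin{lemma}\label{boltz}
Uniformly in $s$ and in low $\xi$,
\[
\|\sk_s\|\le\frac C{\eta_s+\lambda^2\mu^2},\qquad\|\sP\sd_s\sP\|\le\frac{C\omega_s^2}{\eta_s},\qquad\tri\bar\cD_s\tri_s\prec\frac1{\eta_s}.
\]
Let $\mathcal G_s$ be $\cS\bar\cD_s+\gamma\eta_s^{-1}P$, or the same operator with $\bar\cD_s^*$ in place of $\bar\cD_s$. Let $U_{s,s'}$ solve $\partial_sU_{s,s'}=-\lambda^2\mathcal G_sU_{s,s'}$, $U_{s',s'}=1$. Then
\begin{equation}\label{U}
|U_{s,s'}A|_s\prec(\eta_s/\eta_{s'})^{1/2}|A|_{s'}\qquad(s\le s').
\end{equation}
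Finally, if $\eta=\beta/(2t)$ with $\beta>0$ fixed and $\xi/\e\to\xi_0$, then $\eta\sk^*1\to\beta/(\beta+D_E\xi_0^2)$ in $L^2(\varrho_E)$, uniformly in $E\in I$.
\end{lemma}

\begin{lemma}\label{free}
For $E\in I$ and $0\le\eta\le\lambda^2$ the following hold.
\begin{itemize}
\item[(i)] $|M_{xx'}|\prec\la x-x'\ra^{-1/2}$.
\item[(ii)] For $|x-x'|\le r$ we have $M_{xx'}=M^0_{xx'}(E)+O_\prec(\lambda)$, where
\[
M^0_{xx'}(E)=\ell^{-d}\int_{[-\pi\ell,\pi\ell]^d}\frac{e^{ip\cdot(x-x')}}{\tilde e(p)-E-i0}\frac{dp}{(2\pi)^d},\qquad\im M^0_{xx'}=\ell^{-d}\int e^{ip\cdot(x-x')}d\varrho_E .
\]
Moreover $|\partial_E^jM^0_{xx'}|\prec\la x-x'\ra^{j+1}$ for $j\le2$.
\item[(iii)] The symbol of $\cS(M)$ satisfies $|\cS(M)(p)-\theta|\prec\lambda+|\tilde e(p)-E|$.
\item[(iv)] $\|\sF\cS\sF^*-\sS\|\le\lambda$ on every low fibre.
\item[(v)] $\tri\cD_0-\bar\cD_0\tri_0+\|\cT_0^+\|\prec\lambda^{-2+1/12}$.
\end{itemize}
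\end{lemma}

\subsection{The stopping rule}

Let $\tau$ be the first time at which some unit ball contains more than $\ell$ obstacles, or one of the following bounds fails:
\begin{align}
\|G_s-M\|_\infty&\le\Lambda,\tag{S1}\\
\max_x\sum_{x'}|(G_s-M)_{xx'}|^4&\le\Lambda^{9/4}\eta_s^{-1},\tag{S2}\\
\tri\cD_s-\bar\cD_s\tri_s&\le\Lambda^{1/2}\eta_s^{-1},\tag{S3}\\
\|\cT_s^+\|&\le\Lambda^{1/2}\eta_s^{-1}.\tag{S4}
\end{align}
The first alternative has negligible probability, and $\tau>0$ by Lemma \ref{free}(v). We shall show that, outside an event of negligible probability, each of the four bounds holds with a higher power of $\Lambda$ up to and including the time $\min(\tau,1)$. By right continuity the flow is then never stopped.

All stochastic integrals are stopped at $\tau$. Their integrands are evaluated at $s-$, where (S1)--(S4) hold. We use the following form of the matrix Freedman inequality; compare \cite{Tr,BGM}.

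\begin{lemma}\label{fre}
Let $F_s(y,v)$ be predictable $n\times n$ matrices, and let $N_s$ be their integral against the compensated Poisson process. Suppose that, for a deterministic $\beta$,
\[
\|F\|\le\beta,\qquad\int_0^1\Big(\Big\|\int FF^*\dm\Big\|+\Big\|\int F^*F\dm\Big\|\Big)ds\le\beta^2 .
\]
Then $\sup_s\|N_s\|\le\ell^2\beta$ with probability at least $1-2ne^{1-\ell^2}$.
\end{lemma}

\begin{proof}
Take $\beta=1$ and pass to the Hermitian dilation. The Golden--Thompson inequality and $e^F\le1+F+F^2$ bound the drift of $\tr e^{N_s}$ by $\|\int F^2\dm\|\tr e^{N_s}$. So $\exp(-\int_0^s\|\int F^2\dm\|)\tr e^{N_s}$ is a nonnegative supermartingale. Apply the maximal inequality.
\end{proof}

We use the lemma at most $e^{C\ell}$ times, with $n\le e^{2\ell}$, so the exceptional events have negligible total probability. One consequence will be used repeatedly:
\begin{equation}\label{fre2}
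\text{jumps}\prec\beta\eta_s^{-1}\ \text{ and variance rates}\prec\lambda^2\beta^2\eta_s^{-3}\quad\Longrightarrow\quad\|N_s\|\prec\beta\eta_s^{-1}\text{ for all }s .
\end{equation}
To see this, apply the lemma on each interval $[0,s_k]$, where $\eta_{s_k}=2^{-k}\eta_0$, and on $[0,1]$. The same holds for the norms $\tri\cdot\tri_s$. Indeed, work on $\cH$ modulo the identity with the norm $|\cdot|_{s_k}$. This norm dominates $|\cdot|_s$ for $s\le s_k$, and is comparable to it on $[s_{k-1},s_k]$.

\section{Error terms}\label{sec:err}

In this section and the next, $s<\tau$ and we drop the index $s$. The symbol $G^\#$ means $G$ or $G^*$.

\subsection{Consequences of the stopping rule}

By (S1), Lemma \ref{free}(i) and the Ward identity,
\begin{equation}\label{basic}
|G_{xx'}|\prec\Lambda+1(|x-x'|\le r/4),\quad\|G^\#e_x\|\prec\eta^{-1/2},\quad\|G^\#A\|_2+\|AG^\#\|_2\prec\eta^{-1/2}\|A\|_2
\end{equation}
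for $A\in\cH$. Inserting an obstacle $(y,v)$ changes $G$ by
\[
\Delta=-G\mathfrak tG,\qquad\mathfrak t=\lambda vB_y(1+\lambda vGB_y)^{-1}=\lambda vB_y-\lambda^2v^2B_yGB_y+O_\prec(\lambda^3|v|^3).
\]
The matrix $\mathfrak t$ is supported in $U_y\times U_y$, and its Neumann series converges by \eqref{charges}. Between jumps $\dot G=-\lambda^2\theta G^2$. The total drift of $G$ is therefore
\begin{equation}\label{Y}
\dot G+\int\Delta\dm=GYG,\qquad Y=\lambda^2(\cS(G)-\theta)+O_\prec(\lambda^2\Lambda^2),\qquad Y\in\cH,
\end{equation}
with the error measured in operator norm.

Since $\|H-H_0\|\prec\Lambda^2$, Lemma \ref{free}(iii) gives
\begin{equation}\label{shell0}
\|(\cS(M)-\theta)\phi\|\prec\Lambda^2\|\phi\|+\|(H-z)\phi\|,
\end{equation}
and the same for the adjoint. Let $\Theta$ be any of $\lambda^{-2}Y$, $\lambda^{-2}Y^*$ and $\cS(\im G)-\gamma$. By (S1),
\begin{equation}\label{shell}
\|\Theta\phi\|\prec\Lambda\|\phi\|+\|(H-z)\phi\|,\qquad\text{hence}\qquad\|YG\|+\|GY\|\prec\lambda^2\Lambda\eta^{-1}.
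\end{equation}

From \eqref{basic} we also obtain
\begin{equation}\label{jump}
\begin{gathered}
\|\Delta\|_\infty\prec\Lambda^2,\qquad\|\Delta e_x\|\prec\Lambda^2\eta^{-1/2},\qquad\int\|\Delta e_x\|^2\dm\prec\lambda^2\eta^{-2},\\
\int|(\Delta\phi)(x)|^2\dm\prec\lambda^2\Lambda^2\eta^{-2}\|\phi\|^2 .
\end{gathered}
\end{equation}
For the last bound, use $|(\Delta\phi)(x)|\prec\lambda|v|\max_{w,w'\in U_y}|G_{xw}||(G\phi)(w')|$. If $|y-x|>r$, then $|G_{xw}|\prec\Lambda$, and we use $\|G\phi\|\le\|\phi\|/\eta$. The remaining $y$ contribute $O_\prec(\lambda^2r^d\eta^{-1}\|\phi\|^2)$.

In the two traces in \eqref{TD} only $\Pi\im G$ enters. It equals $\Pi\im M^0$ up to $O_\prec(\Lambda)$ in operator norm. With $M^0$ in place of $G$, the first trace is $\la\sF A',\sP\sF A\ra$. In the fibre $\xi$ the second trace is a multiple of $\la a_1(\cdot-\xi)\ra_E$, where $a_1$ is the symbol of $A_1$ and $\la a_1\ra_E=0$. So it has size $O_\prec(|\xi|)$. Consequently
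\begin{equation}\label{loc}
|\tr(g^*\im G\,A_1)|\prec\Lambda\|A'\|_2\|A_1\|_2,\qquad|\tr(A_1'^*f\im G)|\prec\Lambda\|A_1'\|_2\|A\|_2,
\end{equation}
and $\cT-\cD=\eta^{-1}\sF^*\sP\sF+O_\prec(\Lambda/\eta)$. With (S3) this yields
\begin{equation}\label{Tk}
\|\cT-\sF^*\sk_s\sF\|\prec\Lambda^{1/2}\eta^{-1},\qquad\tri\cD\tri\prec\eta^{-1},\qquad\|C_f\|_2^2=-2\la f,\cD f\ra\prec\eta^{-1}|f|^2 .
\end{equation}

\subsection{Fluctuations}

A \emph{test map} is a map $\ba(X)=XA$ or $\ba(X)=AX$ with $A\in\cH$ and $\|A\|_2\le1$, or a map $\ba(X)=[X,A]$ with $A=f\in P\cH$ and $|f|\le1$. In the last case any constant may be subtracted from $A$. Each term of \eqref{D} has the form $\la\bb(G),\ba(G)\ra$.

\begin{lemma}\label{test}
Let $\ba,\bb$ be test maps.
\begin{itemize}
\item[(i)] $\|\ba(G)\|_2\prec\eta^{-1/2}$ and $\|\ba(GYG)\|_2\prec\lambda^2\Lambda\eta^{-3/2}$.
\item[(ii)] If $\mathfrak s(y,v)$ is supported in $U_y\times U_y$ and has entries $O_\prec(\lambda|v|)$, then
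\[
\|\ba(G\mathfrak sG)\|_2\prec\Lambda^2\eta^{-1/2},\qquad\int\|\ba(G\mathfrak sG)\|_2^2\dm\prec\lambda^2\eta^{-2}.
\]
\item[(iii)] The jump $J$ of $\la\bb(G),\ba(G)\ra$ satisfies
\[
|J|\prec\Lambda^2\eta^{-1},\qquad\int\sup_{\ba}|J|^2\dm+\int\sup_{\bb}|J|^2\dm\prec\lambda^2\Lambda^2\eta^{-3}.
\]
The same holds for the jump of $\la A'G^*,GA\ra$ when $\|A\|_2,\|A'\|_2\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first bound is contained in \eqref{basic} and \eqref{Tk}. For the second use \eqref{shell}. In the commutator case write
\[
[GYG,f]=C_fYG+GYC_f+G[Y,f]G,
\]
and note that $[Y,f]\in\cH$ and $\|[Y,f]\|_2\prec\lambda^3$ by \eqref{f1}.

For (ii) and (iii) we need three estimates. Put
\[
\|\phi\|_y=\Lambda\|\phi\|+\|1(|\cdot-y|\le r)\phi\| .
\]
A \emph{column at $y$} is a vector $u=G^\#e_w$ with $w\in U_y$. Maxima below run over these columns.

First, let $A$ or $A^*$ belong to a test map, with the constant in \eqref{f2} removed. Then
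\begin{equation}\label{E1}
|\la\phi,Au\ra|\prec\|\phi\|_y .
\end{equation}
Indeed $\|f_2u\|\prec\lambda$. For $A\in\cH$ we have $\|Au'\|\prec\|A\|_2\|u'\|_\infty$ for every vector $u'$. Apply this to the parts of $u$ inside and outside the ball of radius $r/2$ around $y$, and use \eqref{basic}. By linearity \eqref{E1} also holds for $u=\im G\,e_w$.

Second, for any matrix $X$,
\begin{equation}\label{E2}
\int\max_u\|Xu\|_y^2\,dy\prec\Lambda^2\eta^{-2}\|X\|_2^2 .
\end{equation}
This follows from $\|XG^\#\|_2\le\|X\|_2/\eta$, from $|(XG^\#)_{xw}|\prec\eta^{-1/2}\|X^*e_x\|$, and from \eqref{int}.

Third, let $A^y=f-f(x_y)$ in the commutator case, with $x_y\in\Gamma$ nearest to $y$, and let $A^y=A$ otherwise. For $\phi=A^yu$ or $\phi=(A^y)^*u$,
\begin{equation}\label{E3}
\int\max_u\|\phi\|^2dy\prec\eta^{-1},\qquad\int\max_u\|\phi\|_y^2\,dy\prec\Lambda^2\eta^{-1}.
\end{equation}
For $A\in\cH$ the first bound is \eqref{basic}. In the commutator case it follows from \eqref{f1}, \eqref{Tk} and $\sum_w\|(f-f(w))G^\#e_w\|^2=\|C_f\|_2^2$. The part of $\phi$ within distance $r$ of $y$ contributes $O_\prec(r^{d+2})$, by $\|u\|_\infty\prec1$ and \eqref{f1}. This gives the second bound.

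(ii) The matrix $G\mathfrak sG$ is a sum of $O_\prec(1)$ terms $uu'^*$ with coefficients $O_\prec(\lambda|v|)$, where $u=Ge_w$ and $u'=G^*e_{w'}$. The matrix $\ba(uu'^*)$ consists of terms
\begin{equation}\label{rank}
u\phi^*\ \text{ with }\phi=A^*u',\qquad\text{and}\qquad\phi u'^*\ \text{ with }\phi=Au .
\end{equation}
By \eqref{E1} we can arrange $\|\phi\|\prec1$. This gives the first bound, and \eqref{E3} gives the second.

(iii) The term $\la\bb(\Delta),\ba(\Delta)\ra$ is covered by (ii). By symmetry it remains to treat $\la X,\ba(\Delta)\ra$ with $X=\bb(G)$. By \eqref{rank} we must bound $\la\phi,X^*u\ra$ and $\la\phi,Xu'\ra$.

Uniformly in $\ba$, \eqref{E1} bounds them by $\|X^*u\|_y$ and $\|Xu'\|_y$. Now \eqref{E2} and (i) give the estimate with $\sup_\ba$.

Uniformly in $\bb$, both are $O_\prec(\eta^{-1}\|\phi\|_y)$. To see this, let $A'$ stand for the matrix of $\bb$ or its adjoint. The vectors $X^*u$ and $Xu'$ are sums of terms of two kinds. The first kind is $\eta^{-1}A'\im G\,e_w$, by the Ward identity, and \eqref{E1} applies directly. The second kind is $G^\#A'u''$ with a column $u''$. For it we use \eqref{E1} and
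\[
\|G^\#\phi\|_y\prec(\Lambda\eta^{-1}+r^{d/2}\eta^{-1/2})\|\phi\|\prec\Lambda\eta^{-1}\|\phi\| .
\]
Now \eqref{E3} gives the estimate with $\sup_\bb$, and the choice $\|\phi\|\prec1$ gives the bound on $|J|$.

For $\la A'G^*,GA\ra$ the proof is the same, and only terms of the second kind occur.
\end{proof}

The integrals in (iii) bound the two matrix variances in Lemma \ref{fre}. By \eqref{fre2}, the martingale parts $N$ of $\cD$ and $N^+$ of $\cT^+$ satisfy
\begin{equation}\label{N}
\tri N_s\tri_s+\|N_s^+\|\prec\Lambda\eta_s^{-1}.
\end{equation}

\subsection{Improvement of (S3) and (S4)}

We compute the drift of $\cD$. The terms linear in $GYG$ are $O_\prec(\lambda^2\Lambda\eta^{-2})$ in the norm $\tri\cdot\tri$, by Lemma \ref{test}(i). The remaining term is the $\mathfrak m$-integral of \eqref{D} with $\Delta$ in place of $G$. By Lemma \ref{test}(ii) and \eqref{charges} we may replace $\mathfrak t$ by $\lambda vB_y$ and $\E v^2$ by $1$, with the same error.

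Put $\Xi=\cS(GG^*)=\eta^{-1}\cS(\im G)$. Using $[GB_yG,f]=C_fB_yG+GB_yC_f$, we find that this term is $\lambda^2$ times
\begin{equation}\label{ito}
\la\mathcal R'A',\cS\mathcal RA\ra+\la A_1'G,C_f\Xi\ra-\la C_g,\Xi GA_1\ra-\tfrac12\la C_g,C_f\Xi+\Xi C_f\ra,
\end{equation}
where
\[
\mathcal RA=\Pi(GA_1G^*+C_fG^*),\qquad\mathcal R'A'=\Pi(G^*A_1'G-G^*C_g).
\]
The two cross terms coming from $\la C_g,C_f\ra$ are equal, because $(C_fG^*)^T=-G^*C_f$ and $\cS$ commutes with transposition.

By \eqref{TD},
\[
\la A',(\mathcal R-\cD)A\ra=\eta^{-1}\tr(g^*\im G\,A_1),\qquad\la(\mathcal R'-\cD^*)A',A\ra=\eta^{-1}\tr(A_1'^*f\im G).
\]
So \eqref{loc} and \eqref{Tk} allow us to replace the first term of \eqref{ito} by $\la A',\cD\cS\cD A\ra$. The error is $O_\prec(\Lambda\eta^{-2})|A||A'|$.

Next, $(H-z)C_f=-[H_0,f]G$. For $|f|\le1$ its Hilbert--Schmidt norm is $O_\prec(\lambda\eta^{-1/2})$, by \eqref{f1}, \eqref{basic} and $\sum_x|x||(H_0)_{x0}|\prec1$. Hence \eqref{shell} gives $\|\Theta C_f\|_2\prec\Lambda\eta^{-1/2}$ for $\Theta=\cS(\im G)-\gamma$. The same holds for $C_f\Theta$ by transposition. We may therefore replace $\Xi$ by $\gamma/\eta$, again with the same error. Altogether
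\begin{equation}\label{ric}
d\cD=\lambda^2\Big[\cD\cS\cD+\frac\gamma\eta(P^*\cD+\cD P)\Big]ds+\mathcal E\,ds+dN,\qquad\tri\mathcal E\tri\prec\lambda^2\Lambda\eta^{-2}.
\end{equation}

Since $\partial_s\sk_s=\lambda^2\sk_s\sS\sk_s$, we have
\[
\partial_s\sd_s=\lambda^2\big[\sd_s\sS\sd_s+\gamma\eta_s^{-1}(\sP\sd_s+\sd_s\sP)\big].
\]
By Lemma \ref{free}(iv) and \eqref{dW} below, $\bar\cD$ therefore satisfies \eqref{ric} with $N=0$. Let $\mathcal G,\mathcal G'$ be the two operators of Lemma \ref{boltz}. They obey $|\mathcal GA|+|\mathcal G'A|\prec\eta^{-1}|A|$. The process $\mathcal X=\cD-\bar\cD-N$ is absolutely continuous, and
\[
\dot{\mathcal X}=\lambda^2(\mathcal G'^*\mathcal X+\mathcal X\mathcal G)+\mathcal E',\qquad\tri\mathcal E'\tri\prec\lambda^2\Lambda\eta^{-2}.
\]
Here $\mathcal E'$ absorbs the term quadratic in $\cD-\bar\cD$, by (S3), and the terms containing $N$, by \eqref{N}. Duhamel's formula, \eqref{U} on both sides, and Lemma \ref{free}(v) give
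\[
\tri\mathcal X_{s'}\tri_{s'}\prec\frac{\eta_0}{\eta_{s'}}\cdot\frac\Lambda{\eta_0}+\int_0^{s'}\frac{\eta_s}{\eta_{s'}}\cdot\frac{\lambda^2\Lambda}{\eta_s^2}\,ds\prec\frac\Lambda{\eta_{s'}} .
\]
Thus $\tri\cD-\bar\cD\tri\prec\Lambda/\eta$, which improves (S3).

By Lemma \ref{test}(i) and (ii), the drift of $\cT^+$ is $\lambda^2\cT^+\cS\cT^++O_\prec(\lambda^2\Lambda\eta^{-2})$. By (S4) this is $O_\prec(\lambda^2\Lambda\eta^{-2})$. With \eqref{N} and Lemma \ref{free}(v) we get $\|\cT^+\|\prec\Lambda/\eta$, which improves (S4).

\section{The local law}\label{sec:local}

Write $X=G-M$. Lemma \ref{free}(i) and $\|Me_x\|^2\prec\lambda^{-2}$ give $\sum_{x'}|M_{xx'}|^4\prec r^d+\Lambda^4\lambda^{-2}$. So by (S2),
\begin{equation}\label{four}
\sum_{x'}|G_{xx'}|^4\prec\Lambda^{9/4}\eta^{-1}.
\end{equation}

\subsection{Improvement of (S2)}

Fix $x$. Let $\Omega=\sum_{x'}|X_{xx'}|^4$ and $h(x')=|X_{xx'}|^2\bar X_{xx'}$, so that $\|h\|^2\prec\Lambda^4/\eta$. The jump of $\Omega$ is $4\operatorname{Re}(\Delta h)(x)+J$, where
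\[
|J|\le C\sum_{x'}\big(|X_{xx'}|^2|\Delta_{xx'}|^2+|\Delta_{xx'}|^4\big)\prec\Lambda^4\eta^{-1}.
\]
By \eqref{shell}, the first order drift is
\[
4\operatorname{Re}(GYGh)(x)\prec\eta^{-1/2}\|YG\|\,\|h\|\prec\lambda^2\Lambda^3\eta^{-2}.
\]
The quartic part of $J$ has $\mathfrak m$-integral $O_\prec(\lambda^2\Lambda^4\eta^{-2})$ by \eqref{four}. The integral of the other part is $O_\prec(\lambda^2\la\phi,\cT\psi\ra)$, where $\phi$ and $\psi$ are the diagonal matrices
\[
\phi(w')=\sum_{|w-w'|\le2\ell}|G_{xw}|^2,\qquad\psi(x')=|X_{xx'}|^2 .
\]
As functions, they have $\ell^1$ norms $O_\prec(\eta^{-1})$ and squared $\ell^2$ norms $O_\prec(\Lambda^2\eta^{-1})$.

By \eqref{Tk} we may replace $\cT$ by $\sF^*\sk_s\sF$ at a cost $O_\prec(\Lambda^{5/2}\eta^{-2})$. For low $\xi$ we have $\lambda^2\mu^2\ge\xi^2/\lambda$. Hence the fibres with $\xi^2\ge\lambda\eta/\Lambda$ have norm $O_\prec(\Lambda/\eta)$, and they contribute $O_\prec(\Lambda^3\eta^{-2})$. Since $d\ge2$, the other fibres form a fraction $O_\prec(\lambda\eta/\Lambda)$ of all fibres. They contribute
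\[
O_\prec\big(\lambda\eta\Lambda^{-1}\cdot\eta^{-1}\|\phi\|_{\ell^1}\|\psi\|_{\ell^1}\big)=O_\prec(\lambda\Lambda^{-1}\eta^{-2}).
\]
So $\int|J|\dm\prec\lambda^2\Lambda^{5/2}\eta^{-2}$.

Together with \eqref{jump}, this shows that the jumps of $\Omega$ are $O_\prec(\Lambda^4/\eta)$ and that its variance rate is $O_\prec(\lambda^2\Lambda^6\eta^{-3})$. By \eqref{fre2} and \eqref{int} we obtain $\Omega\prec\Lambda^{5/2}/\eta$, which improves (S2).

\subsection{Improvement of (S1)}

By \eqref{Y} and \eqref{shell0}, entrywise,
\begin{equation}\label{GYG}
GYG=\lambda^2G\cS(X)G+O_\prec(\lambda^2\Lambda^2\eta^{-1}).
\end{equation}
The first term is too large to be integrated directly. We remove it by a change of unknown. Define $\cK F=(\eta/\gamma)G\cS(F)G$, acting on all matrices with the norm $\|\cdot\|_\infty$.

\begin{lemma}\label{inv}
In this norm, $\|\cK\|\prec1$ and $\|(1-\cK)^{-1}\|\prec1$.
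\end{lemma}

\begin{proof}
Put $n(\psi)=\|G^\#\psi\|^2+\Lambda^{-2}\|\psi\|^2$. By the Ward identity, \eqref{shell} and $\|G^\#\psi\|\|\psi\|\le\Lambda n(\psi)$,
\[
\int n(B_yG^\#\psi)dy\le\eta^{-1}\la G^\#\psi,\cS(\im G)G^\#\psi\ra+C\Lambda^{-2}\|G^\#\psi\|^2\le\frac\gamma\eta\big(1+O_\prec(\Lambda)\big)n(\psi).
\]
We have
\[
(\cK^kF)_{xx'}=(\eta/\gamma)^k\int\big\la B_{y_k}G^*\cdots B_{y_1}G^*e_x,\,F\,B_{y_k}G\cdots B_{y_1}Ge_{x'}\big\ra\,dy_1\cdots dy_k .
\]
On $U_{y_k}$ the matrix $F$ has norm $O_\prec(\|F\|_\infty)$. Apply the Schwarz inequality, integrate $y_k$, and use the previous bound $k-1$ times. Since $n(e_x)\prec\eta^{-1}$, this gives
\[
\|\cK^k\|\prec(1+O_\prec(\Lambda))^k\prec1\qquad(k\le\ell).
\]
For $k>\ell$ use $\Pi\cK=(\eta/\gamma)\cT^+\cS$ and (S4). They give $\|\cK^k\|\prec|\Gamma|(C\Lambda^{1/2})^{k-1}\le2^{-k}$. Now sum the Neumann series.
\end{proof}

Let $Z=(1-\cK)^{-1}X$. Then $Z_0=0$ and $\|Z\|_\infty\prec\Lambda$. The jump $\cK'$ of $\cK$ is
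\[
\cK'F=(\eta/\gamma)\big(\Delta\cS(F)G+G\cS(F)\Delta+\Delta\cS(F)\Delta\big).
\]
By \eqref{jump} it has norm $O_\prec(\Lambda^2)$. So the jump $Z'$ of $Z$ is well defined, and
\begin{equation}\label{Zj}
Z'=(1-\cK)^{-1}(\Delta+\cK'Z+\cK'Z'),\qquad\|Z'\|_\infty\prec\Lambda^2 .
\end{equation}

For a family of matrices $F(y,v)$ let $[F]=\max_{x,x'}(\int|F_{xx'}|^2\dm)^{1/2}$. By Minkowski's inequality, $[(1-\cK)^{-1}F]\prec[F]$. From \eqref{four} and the Schwarz inequality,
\[
[\Delta]\prec\lambda\Lambda^{9/8}\eta^{-1/2}.
\]
From \eqref{jump}, with $\phi=\cS(Z)Ge_{x'}$ and $\Delta^T=\Delta$, we get $[\cK'Z]\prec\lambda\Lambda^2\eta^{-1/2}$.

For the last term in \eqref{Zj} we use
\[
|(\Delta\cS(Z')G)_{xx'}|\le\|\Delta e_x\|\,\|\cS(Z')Ge_{x'}\|,\qquad\int\|\cS(Z')Ge_{x'}\|^2\dm\prec\eta^{-1}[Z']^2,
\]
and $|(\Delta\cS(Z')\Delta)_{xx'}|\prec\Lambda^2\|\Delta e_x\|\|\Delta e_{x'}\|$. With \eqref{jump} these give
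\[
[\cK'Z']\prec\Lambda^2[Z']+\lambda\Lambda^4\eta^{-1/2},\qquad\int|(\cK'Z')_{xx'}|\dm\prec\lambda\eta^{-1/2}[Z']+\lambda^2\Lambda^2\eta^{-1}.
\]
Hence $[Z']\prec\lambda\Lambda^{9/8}\eta^{-1/2}$. By Lemma \ref{fre} and \eqref{int}, all entries of the martingale part of $Z$ are $O_\prec(\Lambda^{9/8})$.

Since $\dot\eta=-\lambda^2\gamma$, the drift of $Z$ is $(1-\cK)^{-1}$ applied to
\begin{multline*}
GYG-\lambda^2G\cS(Z)G+\frac\eta\gamma\int\Delta\cS(Z)\Delta\dm\\
+\frac\eta\gamma\big(GYG\,\cS(Z)G+G\cS(Z)\,GYG\big)+\int\cK'Z'\dm .
\end{multline*}
The second line has entries $O_\prec(\lambda^2\Lambda^{9/8}/\eta)$, by \eqref{shell} and the bound just proved. The third term of the first line equals
\[
G\Big(\int\mathfrak t\,(\cK Z)\,\mathfrak t\dm\Big)G=\lambda^2G\cS(\cK Z)G+O_\prec(\lambda^2\Lambda^2/\eta).
\]
By \eqref{GYG}, the first line is therefore $\lambda^2G\cS(X-Z+\cK Z)G$ up to $O_\prec(\lambda^2\Lambda^2/\eta)$. But $X-Z+\cK Z=0$.

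Integrating, we find $\|Z\|_\infty\prec\Lambda^{9/8}$. So $\|X\|_\infty\prec\Lambda^{9/8}$ for $s<\tau$. A jump at $\tau$ adds only $O_\prec(\Lambda^2)$. This improves (S1).

\begin{proof}[Proof of Theorem \ref{res}]
Outside an event of negligible probability the flow is not stopped. At $s=1$, (S1) and \eqref{Tk} give \eqref{res1}. For $f=e^{i\xi\cdot x}$ we have $\|\sF f\|^2\le CL^d$ and $|f|_1^2\prec L^d$. So \eqref{res2} follows from $\|C_f\|_2^2=-2\la f,\cD f\ra$, (S3) and the bound on $\sP\sd_1\sP$ in Lemma \ref{boltz}.
\end{proof}

\section{Convergence to the heat equation}\label{sec:heat}

From now on $s$ is the physical time, and $f=e^{i\xi\cdot x}$. Note that $|\xi|=o(\lambda^2)$. Choose $I$ and cutoffs $\varphi,\varphi_1\in C_c^\infty(\operatorname{int}I)$ with values in $[0,1]$, such that $\varphi=1$ near $\operatorname{supp}\nu$ and $\varphi_1=1$ on $\operatorname{supp}\varphi$.

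Apply Theorem \ref{res} on a net of mesh $t^{-30}$. Outside a translation invariant event of negligible probability we then have $\|H-H_0\|\prec\Lambda^2$, and $\|G-M\|_\infty\le2\Lambda$ for all $E\in I$ and $t^{-10}\le\eta\le\lambda^2$. Every quantity below has a deterministic bound by a power of $t$, so exceptional events can be ignored in expectations.

We use two simple facts. For $\chi\in C^2$ supported in a fixed compact set, Duhamel's formula gives
\begin{equation}\label{lip}
\|\chi(H)-\chi(H_0)\|\prec\Lambda^2\|\chi\|_{C^2}.
\end{equation}
In particular $\Psi_0=\varphi(H)\Psi_0+o(1)$. Next, let $K$ be a random linear map on $\ell^2(\Gamma)$ such that $K^*K$ has a translation invariant law. Then $\E K^*K$ is a nonnegative Fourier multiplier. The Fourier coefficients of $\Psi_0$ are $L^{-d/2}\hat\psi_0(p)$, so
\begin{equation}\label{stat}
\E\|K\Psi_0\|^2\le CL^{-d}\,\E\|K\|_2^2 .
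\end{equation}

\subsection{Radial observables}

Let $\mathcal F(T)=\la\Psi_{Tt},f\Psi_{Tt}\ra$. For $\beta>0$ and $\eta=\beta/(2t)$, Plancherel's theorem gives
\[
\beta\int_0^\infty e^{-\beta T}\mathcal F(T)dT=\frac\eta\pi\int\la\Psi_0,G^*fG\Psi_0\ra dE .
\]
Energies outside $I$ contribute $o(1)$, because $\Psi_0=\varphi(H)\Psi_0+o(1)$.

Let $E\in I$. The entries of $\eta G^*fG$ are $O_\prec(1)$, we have $\|\Psi_0\|_{\ell^1}\prec1$, and $\Psi_0$ has tails $O(\ell^{-N})$ outside $|x|\le\ell$. So we may replace $G^*fG$ by $\cT^*f$. By \eqref{res1}, the matrix $\eta(\cT^*-\sF^*\sk^*\sF)f$ has squared Hilbert--Schmidt norm $O_\prec(\Lambda|\Gamma|)$. By translation invariance each of its entries has second moment $O_\prec(\Lambda)$, so it can be dropped. What remains is
\[
\frac1\pi\int_IdE\int\overline{\hat\psi_0(p+\xi)}\,\hat\psi_0(p)\,(\eta\sk^*1)(p)\,d\varrho_E(p)+o(1).
\]
By Lemma \ref{boltz} this tends to $\int\beta(\beta+D_E\xi_0^2)^{-1}\nu(dE)$. The function $\mathcal F$ is bounded, and exponentials span a dense subspace of $L^1(0,\infty)$. Hence, in probability,
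\begin{equation}\label{weak}
\int\phi(T)\mathcal F(T)dT\to\iint\phi(T)e^{-D_E\xi_0^2T}\nu(dE)\,dT\qquad(\phi\in L^1(0,\infty)).
\end{equation}

To remove the time average, fix $\sigma>0$ and let $|\sigma'|\le\sigma$. We have
\[
|\mathcal F(1+\sigma')-\mathcal F(1)|\le C\|K\Psi_0\|+o(1),\qquad K=[f,e^{-i\sigma'tH}]\varphi(H)e^{-itH}.
\]
Take $\eta=1/(\sigma t)$. In an eigenbasis of $H$,
\[
\|K\|_2^2\le C\sum_{j,k}|f_{jk}|^2\varphi(E_k)^2\frac{(E_j-E_k)^2}{(E_j-E_k)^2+\eta^2}\le C\int_I\eta\|[G,f]\|_2^2\,dE .
\]
The last step follows by keeping only $|E-E_k|\le\eta$ in the integral. By \eqref{stat} and \eqref{res2},
\[
\E|\mathcal F(1+\sigma')-\mathcal F(1)|^2\le C\sigma\xi_0^2+o(1),
\]
uniformly in $\sigma'$. Apply \eqref{weak} with $\phi=\sigma^{-1}1_{[1,1+\sigma]}$ and let $\sigma\to0$. This proves Theorem \ref{heat} with the constant function $1$ in place of $a$.

Let $\chi\in C_c^\infty(0,\infty)$. By \eqref{lip}, $\chi(H_0)\Psi_t=e^{-itH}\chi(H_0)\Psi_0+o(1)$. Polarization in $\psi_0$ then proves the theorem for $a=\chi(e(p))$.

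Since $\Psi_t=\varphi(H_0)\Psi_t+o(1)$, a general $a$ may be multiplied by $\varphi(e(p))$. It can then be approximated uniformly by finite sums of functions $\chi(e(p))\mathsf Y(p/|p|)$, with $\chi$ real and $\mathsf Y$ a real spherical harmonic. It remains to prove that the limit is zero when $\mathsf Y$ has positive degree.

\subsection{The effect of one obstacle}

Let $t/2\le s\le t$ and $\Phi(E)=e^{-isE}\varphi(E)$. We now write $\Psi=\Phi(H)\Psi_0$. This solves the Schr\"odinger equation and differs from $\Psi_s$ by $o(1)$. A superscript $+$ means that one obstacle $(y,v)$ has been added. By \eqref{jump} the bound $\|G^+-M\|_\infty\prec\Lambda$ holds too. Let $M(E)$ be $M$ at $\eta=0$, and put $\Phi^{[1]}(E,E')=(\Phi(E)-\Phi(E'))/(E-E')$.

\begin{lemma}\label{dd}
For $H'=H$ or $H'=H^+$, all $x,w\in\Gamma$ and all real $E'$,
\[
\Phi(H')_{xw}\prec\Lambda,\qquad\Phi^{[1]}(H',E')_{xw}=-\Phi(E')M_{xw}(E')+O_\prec(\Lambda).
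\]
The product on the right is read as zero for $E'\notin I$.
\end{lemma}

\begin{proof}
Let $\chi$ be supported in $\operatorname{supp}\varphi$, with supremum and Lipschitz constant at most $Ct^6$. Convolution with the Poisson kernel of width $t^{-10}$ changes $\chi$ uniformly by $O(t^{-1})$. So the local law gives
\begin{equation}\label{fc}
\chi(H')_{xw}=\frac1\pi\int\chi(E)\im M_{xw}(E)\,dE+O_\prec(\Lambda\|\chi\|_{L^1}+t^{-1}).
\end{equation}
We apply this to $\chi=\Phi$, to $\chi=\Phi(E)/(E-E')$ for $E'\notin I$, and to $\chi=\Phi(E)/(E-z')$ for $z'=E'+it^{-3}$, $E'\in I$. In each case $\|\chi\|_{L^1}\prec1$.

We claim that the integral in \eqref{fc} is $O_\prec(\Lambda)$. For $|x-w|>r$ this follows from Lemma \ref{free}(i). Otherwise replace $M$ by $M^0$. The Fourier transform of $\varphi\im M^0_{xw}$ at $\sigma$ is $O_\prec(r^3\sigma^{-2})$. This settles the first case, and the second is the same. In the third case write $(E-z')^{-1}=i\int_0^\infty e^{-i\sigma(E-z')}d\sigma$. Only frequencies $s+\sigma\ge s$ occur, so the integral is $O_\prec(r^3/s)$.

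This proves the lemma, except for the second formula with $E'\in I$. There we use
\[
\Phi^{[1]}(H',E')=\big[\Phi(H')-\Phi(E')-it^{-3}\Phi^{[1]}(H',E')\big](H'-z')^{-1}.
\]
The first term was just estimated, and the second is given by the local law. The last has entries $O_\prec(t^{-3}\cdot t\cdot t^{3/2})$ by the Ward identity.
\end{proof}

In terms of the spectral projections $\pi_j^+$ of $H^+$ and $\pi_k$ of $H$,
\begin{equation}\label{doi}
\Psi^+-\Psi=\lambda v\sum_{j,k}\Phi^{[1]}(E_j^+,E_k)\,\pi_j^+B_y\pi_k\Psi_0 .
\end{equation}
Summing first over $k$, we write this as $\lambda v\sum_wB_y(w)\kappa_w(H^+)e_w$, where $\kappa_w(E)=(\Phi^{[1]}(H,E)\Psi_0)(w)$. Lemmas \ref{dd} and \ref{free}(i) give
\begin{equation}\label{glob}
\|\Psi^+-\Psi\|\prec\lambda|v|(\Lambda+\la y\ra^{-1/2}),\qquad\sum_x\la x\ra^{-1/2}|\Psi(x)|^2\prec\Lambda^{1/(2d)}.
\end{equation}
For the second bound, use $|\Psi(x)|\prec\Lambda$ for $|x|\le\Lambda^{-1/d}$.

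Now sum first over $j$ in \eqref{doi}. Then
\[
(\Psi^+-\Psi)(x)=\lambda v\sum_wB_y(w)\big(\kappa_{xw}(H)\Psi_0\big)(w),\qquad\kappa_{xw}(E')=\Phi^{[1]}(H^+,E')_{xw}.
\]
Let $U_y'$ be the ball of radius $3\ell$ around $y$, and let $x\in U_y'$. By Lemmas \ref{dd} and \ref{free}(ii) and by \eqref{lip},
\[
\big\|\kappa_{xw}(H)+(\varphi_1M^0_{xw})(H_0)\,\Phi(H)\big\|\prec\Lambda .
\]
Hence on $U_y'$,
\begin{equation}\label{near}
\Psi^+-\Psi=-\lambda v\,\mathsf M_y\Psi+\epsilon_{y,v},\qquad(\mathsf M_y\Psi)(x)=\sum_wB_y(w)\big((\varphi_1M^0_{xw})(H_0)\Psi\big)(w).
\end{equation}
We have $\int\|\mathsf M_y\Psi\|^2dy\prec1$. The linear map $\Psi_0\mapsto(\epsilon_{y,v})_{y,v}$, with values in $L^2(\mathfrak m;\ell^2)$, is translation covariant. Its squared Hilbert--Schmidt norm is $O_\prec(\lambda^2\Lambda^2L^d)$. By \eqref{stat},
\begin{equation}\label{eps}
\E\int\|\epsilon_{y,v}\|^2\dm\prec\lambda^2\Lambda^2 .
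\end{equation}

\subsection{Isotropy at a prescribed time}

Let $a$ be real and range over a bounded subset of $C_c^\infty(\R^d\setminus\{0\})$. Put $A=\Pi(fa(p))=fa(p)+O(\ell^{-N})$ and $\mathcal F=\la\Psi,A\Psi\ra$. Let $\mathsf La$ denote the function obtained by applying $\mathsf L_E$ on each sphere. We claim that, uniformly in $a$ and $s\in[t/2,t]$,
\begin{equation}\label{kin}
\E\,\bar{\mathcal F}\,\la\Psi,i[H,A]\Psi\ra=\lambda^2\,\E\,\bar{\mathcal F}\,\la\Psi,f\,(\mathsf La)(p)\Psi\ra+o(\lambda^2).
\end{equation}

First, $\|[H_0,A]\|\le C|\xi|=o(\lambda^2)$. Next put $\mathsf C_y=i[B_y,A]$, a bounded matrix supported in $U_y'\times U_y'$. The Mecke formula \cite[Theorem 4.1]{LP} expresses the expectation of a sum over the obstacles as the $\mathfrak m$-integral of the expectation with one obstacle added. Since $\E v=0$, it shows that the potential contributes
\[
\E\int\lambda v\big[\bar{\mathcal F}^+\la\Psi^+,\mathsf C_y\Psi^+\ra-\bar{\mathcal F}\la\Psi,\mathsf C_y\Psi\ra\big]\dm .
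\]
By \eqref{glob}--\eqref{eps}, replacing $\mathcal F^+$ by $\mathcal F$ costs $O_\prec(\lambda^2\Lambda^{1/(2d)})$. Now insert \eqref{near}. The terms that contain $\epsilon_{y,v}$ or are quadratic in $\Psi^+-\Psi$ are $O_\prec(\lambda^2\Lambda)$. Up to a factor $\E v^2=1+O(\Lambda^2)$, we are left with
\[
-\lambda^2\,\E\,\bar{\mathcal F}\,\Big\la\Psi,\int(\mathsf C_y\mathsf M_y+\mathsf M_y^*\mathsf C_y)\,dy\;\Psi\Big\ra .
\]
Moving $f$ to the left in the integral costs $O_\prec(|\xi|)$. What remains of the integral is then a Fourier multiplier. On a plane wave of momentum $p$, the map $\mathsf M_y$ acts as $\varphi_1(e(p))M^0(e(p))B_y$. By \eqref{alias} below, the symbol of the multiplier is
\[
2\varphi_1(e(p))\operatorname{Re}\,i\int|\hat B(p-p')|^2\frac{a(p')-a(p)}{e(p')-e(p)-i0}\frac{dp'}{(2\pi)^d}+O_\prec(\lambda)=-\varphi_1(e(p))\,\mathsf La(p)+O_\prec(\lambda).
\]
Since $\varphi_1(H_0)\Psi=\Psi+o(1)$, this proves \eqref{kin}.

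Finally, let $a=\chi(e(p))\mathsf Y(p/|p|)$ with $\mathsf Y$ of positive degree. By rotation invariance $\mathsf L_E\mathsf Y=-g(E)\mathsf Y$, where $g$ is smooth and $g\ge c>0$ on $\operatorname{supp}\chi$. Fix $R$. For $t-R\lambda^{-2}\le s\le t$ use the observable
\[
a_s=e^{-\lambda^2(t-s)g(e(p))}a,\qquad\partial_sa_s=-\lambda^2\mathsf La_s .
\]
By \eqref{kin}, the corresponding $\E|\mathcal F|^2$ has $s$-derivative $o(\lambda^2)$. At the left endpoint it is at most $Ce^{-2cR}+o(1)$. The same bound therefore holds at $s=t$. Letting $R\to\infty$ completes the proof of Theorem \ref{heat}. \qed

\appendix

\section{Estimates on the Boltzmann operator}\label{A}

The quadratic form of $\gamma-\sS$ is
\[
\tfrac12\iint|\hat B(p-p')|^2|g(p)-g(p')|^2d\varrho_E\,d\varrho_E .
\]
The radial function $\hat B$ is nonzero on annuli of arbitrarily small radius. Any two points of $\Sigma_E$ are joined by a chain whose steps lie in such an annulus. So the kernel of $\gamma-\sS$ consists of the constants. The operator $\sS$ is compact and, after rescaling the sphere, continuous in $E$. Hence there is a spectral gap, uniformly for $E\in I$.

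\begin{proof}[Proof of Lemma \ref{boltz}]
Put $\zeta=\xi/\lambda^2$ and
\[
\kappa=\lambda^2\sk_s=\big(\alpha_s+s(\gamma-\sS)+\tfrac i2\zeta\cdot p\big)^{-1}.
\]
Indices $0$ and $1$ refer to the ranges of $\sP$ and $1-\sP$. Since $\alpha_s\ge(1-s)\gamma$, the $11$ block $n$ of $\kappa^{-1}$ satisfies $\operatorname{Re}n\ge c$. We claim that
\begin{equation}\label{blocks}
|\kappa_{00}|\le\frac C{\alpha_s+\mu^2},\quad|\kappa_{00}-\alpha_s^{-1}|\le\frac{C\omega_s^2}{\alpha_s},\quad\|\kappa_{01}\|+\|\kappa_{10}\|\le\frac{C\mu}{\alpha_s+\mu^2},\quad\|\kappa_{11}\|\le C .
\end{equation}

For $|\zeta|\le1$ the block $n$ is bounded, so $\operatorname{Re}n^{-1}\ge c$. The Schur complement formula
\[
\kappa_{00}^{-1}=\alpha_s+\tfrac14\big\la(\zeta\cdot p)\,n^{-1}(\zeta\cdot p)\big\ra_E
\]
and the corresponding formulas for the other blocks give \eqref{blocks}. If $s=1$ and $\alpha_1,\zeta\to0$, the second term is $\frac12D_E\zeta^2(1+o(1))$. This proves the last assertion of the lemma.

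For $|\zeta|\ge1$ it suffices to show $\|\kappa\|\le C$. Let $\phi=\kappa g$. Taking real parts gives $\alpha_s\|\phi\|\le\|g\|$ and $\|\phi_1\|^2\le C\|g\|\|\phi\|$. The equation itself gives $\|(\zeta\cdot p)\phi\|\le C(\|g\|+\|\phi_1\|)$. As $\phi_0$ is constant, it follows that $\|\phi_0\|\le C(\|g\|+\|\phi_1\|)$. Hence $\|\phi\|\le C\|g\|$.

Let $\sW_s=\omega_s\sP+(1-\sP)$. Then $\|\sW_s\sF A\|\prec|A|_s$, and \eqref{blocks} implies
\begin{equation}\label{dW}
|\la\phi',\sd_s\phi\ra|\le C\eta_s^{-1}\|\sW_s\phi'\|\,\|\sW_s\phi\| .
\end{equation}
This proves the first three bounds of the lemma.

For \eqref{U}, consider
\[
\su_{s,s'}=\sk_s^{-1}\sk_{s'}=1+(s'-s)\lambda^2\sS\sk_{s'} .
\]
It solves $\partial_s\su=-\lambda^2(\sS\sd_s+\gamma\eta_s^{-1}\sP)\su$. Since $s'-s\le\alpha_s/\gamma$ and $\sS$ commutes with $\sP$, \eqref{blocks} gives
\[
|\su_{00}|\le C\frac{\alpha_s+\mu^2}{\alpha_{s'}+\mu^2},\qquad\|\su_{01}\|+\|\su_{10}\|\le\frac{C\alpha_s\mu}{\alpha_{s'}+\mu^2},\qquad\|\su_{11}\|\le C .
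\]
Inserting the weights, we obtain
\begin{equation}\label{uW}
\|\sW_s\su_{s,s'}\phi\|\le C(\eta_s/\eta_{s'})^{1/2}\|\sW_{s'}\phi\| .
\end{equation}

We have $\sF U_{s,s'}=\tilde\su_{s,s'}\sF$, where $\tilde\su$ solves the same equation with $\sF\cS\sF^*$ in place of $\sS$. By Lemma \ref{free}(iv) and \eqref{dW}, the two generators differ by $O(\lambda^3/\eta_s)$ in the weighted norm. So Duhamel's formula and \eqref{int} extend \eqref{uW} to $\tilde\su$. This bounds $PU_{s,s'}A$, because $\sF P=\sP\sF$. Finally
\[
QU_{s,s'}A=QA+\lambda^2\int_s^{s'}Q\cS\sF^*\sd_\sigma\tilde\su_{\sigma,s'}\sF A\,d\sigma ,
\]
and \eqref{dW} and \eqref{uW} bound this by $O_\prec((\eta_s/\eta_{s'})^{1/2}|A|_{s'})$. Passing to $\bar\cD^*$ only changes the sign of $\xi$ in $\sk_s$.
\end{proof}

\section{Estimates on propagators}\label{B}

\begin{proof}[Proof of Lemma \ref{free}]
Let $m(p)=(\tilde e(p)-z_0)^{-1}$, where $\im z_0\asymp\lambda^2$ and $|z_0-E|\le C\lambda^2$. The kernel of $M$ is the periodization of the corresponding kernel on $\ell^{-1}\Z^d$. After $d+1$ integrations by parts the latter is $O_\prec(\lambda^{-2d-4}|x|^{-d-1})$. So the periodic images contribute $O(L^{-1})$.

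(i), (ii) Split the momentum integral by a smooth cutoff in $\tilde e(p)$, equal to one near $I$ and compactly supported in $(0,\infty)$. The outer part has a smooth symbol and is harmless. The inner part is a Cauchy integral over $E'$ of the Fourier transform of $\varrho_{E'}$. That transform is $O(\la x\ra^{-1/2})$ for $d\ge2$, and its $j$-th derivative in $E'$ is $O(\la x\ra^j)$. The first bound gives (i), with a logarithmic loss. The second bounds the $j$-th derivative of the Cauchy integral by $C\la x\ra^{j+1}$ up to the real axis. This gives (ii).

(iii), (iv) Let $R(x-x')$ be the factor by which $\cS$ multiplies $X_{xx'}$. By Poisson summation and the decay of $B$ and $\hat B$,
\begin{equation}\label{alias}
\ell^{-d}\sum_xR(x)e^{-i(p-p')\cdot x}=|\hat B(p-p')|^2+O(\ell^{-N})
\end{equation}
for bounded $p$ and all $p'\in[-\pi\ell,\pi\ell]^d$. This gives (iv). With (ii), it also gives $\cS(M)(p)=\theta+O_\prec(\lambda)$ on $\Sigma_E$. The symbol of $\cS(M)$ has gradient $O_\prec(1)$, and $\operatorname{dist}(p,\Sigma_E)\le C|\tilde e(p)-E|$. This proves (iii).

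(v) At $s=0$ all operators preserve the fibres. Put $m_\xi(p)=m(p+\xi)$. The four terms of \eqref{D} are sums over $p$ of the symbols of the two test matrices times
\begin{equation}\label{kern}
m_\xi\bar m,\qquad(m_\xi-m)\bar m,\qquad-\overline{(m_\xi-m)}\,m_\xi,\qquad-\tfrac12|m_\xi-m|^2 ,
\end{equation}
respectively. For $\cT_0^+$ the factor is $m_\xi m$. As $L\ge\lambda^{-200}$, the sums may be replaced by integrals. This remains true after each $m_\xi-m$ is divided by $\mu\asymp\omega_0$.

Let $\xi$ be low. We have $|m_\xi-m|\prec\mu(|m|+|m_\xi|)$, so each commutator carries its weight. The integral of $|m|^2+|m_\xi|^2$ is $O_\prec(\lambda^{-2})$, and the region $|\tilde e-E|>\lambda$ contributes only $O_\prec(\lambda^{-1})$ to it.

In the remaining shell let $p_E$ be the radial projection of $p$ onto $\Sigma_E$. Evaluate the test symbols and the Jacobian at $p_E$, at a relative cost $O_\prec(\lambda)$. Replace $m_\xi$ by $m'=(e+\xi\cdot p_E-z_0)^{-1}$, using
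\[
|m_\xi-m'|\le C\lambda^{-1}|\xi||m'|\le C\lambda^{1/2}\mu|m'| .
\]
Then extend the $e$-integral to $\R$. The total error is $O_\prec(\lambda^{-3/2})$ in the weighted norm. By residues,
\[
\frac1\pi\int m'\bar m\,de=\frac1{\eta_0+\frac i2\xi\cdot p_E}=\sk_0,\qquad\int m'm\,de=0 .
\]
So the factors \eqref{kern} become $\sk_0$, $\sk_0-\eta_0^{-1}$, $\sk_0-\eta_0^{-1}$ and $\operatorname{Re}\sk_0-\eta_0^{-1}$. The imaginary part of $\sk_0$ is odd in $p$, so these are exactly the four blocks of $\sd_0$. The main term of $\cT_0^+$ vanishes.

If $\xi$ is not low, then $P=0$ and $\bar\cD_0=0$. It suffices to bound $\int|m_\xi||m|\,dp$. Suppose that both $\tilde e(p)$ and $\tilde e(p+\xi)$ are within $\lambda^{11/6}$ of $E$. Then $|\xi\cdot p+\xi^2/2|\le2\lambda^{11/6}$. For each $|p|$ this confines $p/|p|$ to a set of measure $O(\lambda^{1/6})$. On this region $\int|m|^2\prec\lambda^{-11/6}$. The complement splits into two parts, on each of which the same bound holds for $m$ or for $m_\xi$. The Schwarz inequality gives $\int|m_\xi||m|\prec\lambda^{-2+1/12}$.
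\end{proof}

\section{Discretization}\label{C}

\begin{proof}[Proof of Theorem \ref{disc}]
Normalize $\|\psi_0\|=1$, and write $H^{\rm c}$ for the operator \eqref{H} with the original charges. We construct one function that approximates both evolutions.

Let $\sigma=\ell^{1/4}$. Periodize $B$ on $\mathbb T$ and keep only its Fourier modes $|k|\le\sigma$. With this profile and the charges $\tilde v_j$, form a potential $V^\flat$ on $\mathbb T$. Put $H^\flat=e(p)+\lambda V^\flat$ on $L^2(\mathbb T)$. Outside an event of negligible probability, $\|\lambda V^\flat\|_\infty\le1$, and $V^\flat$ is uniformly negligibly close to $\sum_j\tilde v_jB(x-y_j)1(|x-y_j|\le\ell)$.

\emph{Momentum cutoff.} Let $\phi_0$ be the periodization of $\psi_0$, and let $n=\lfloor\sigma\rfloor$. Each factor $V^\flat$ raises the momentum by at most $\sigma$. Hence $\|(H^\flat)^n\phi_0\|\le(C\sigma^4)^n$. With $R=2C\sigma^4$ and $\pi_R=1(|H^\flat|\le R)$, this gives $\|(1-\pi_R)\phi_0\|\le2^{-n}$.

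For $P_k=1(|p|>k)$ we have
\[
e(p)P_{k+\sigma}\pi_R=P_{k+\sigma}\pi_RH^\flat-P_{k+\sigma}\lambda V^\flat P_k\pi_R .
\]
So $\|P_{k+\sigma}\pi_R\|\le\frac12\|P_k\pi_R\|$ when $k^2/2\ge R+2$. Iterating $n$ times, we obtain $\|P_{\ell/4}e^{-isH^\flat}\phi_0\|\le C2^{-n}$ for all $s$.

Put $\phi_s=(1-P_{\ell/2})e^{-isH^\flat}\phi_0$. It solves the Schr\"odinger equation for $H^\flat$ up to a trigonometric polynomial of negligible norm with momenta $|p|\le\ell$. On such polynomials the sampling map $\phi\mapsto\ell^{-d/2}\phi|_\Gamma$ is isometric and carries $e(p)$ to $H_0$. By Duhamel's formula, the sample of $\phi_t$ differs negligibly from $\Psi_t$.

\emph{Comparison on $\R^d$.} Let $0\le\chi\le1$ be a smooth compactly supported function equal to one near the origin. Put $\tilde\psi_s=\chi(x/\sqrt L)\phi_s$ and
\[
V_>=\sum_j(v_j-\tilde v_j)B(x-y_j).
\]
With probability tending to one, $(i\partial_s-H^{\rm c})\tilde\psi_s+\lambda V_>\tilde\psi_s$ has norm $O_\prec(L^{-1/2})$ for all $s\le t$. Also $\la\psi_0,\tilde\psi_0\ra\to1$ and $\|\tilde\psi_s\|\le1+o(1)$. We show below that
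\begin{equation}\label{big}
\int_0^t\lambda\,\E|\la\psi_s,V_>\tilde\psi_s\ra|\,ds\to0 .
\end{equation}
It follows that $\la\psi_t,\tilde\psi_t\ra\to1$ in probability. Hence $\|\psi_t-\tilde\psi_t\|\to0$ and $\|\phi_t-\tilde\psi_t\|_{L^2(\mathbb T)}\to0$.

The function $\tilde\psi_t$ is supported in $|x|\le C\sqrt L$, and $a(p)$ has a Schwartz kernel. So in this state the observable $e^{i\xi'\cdot x}a(p)$ on $\R^d$ and the observable $e^{i\xi\cdot x}a(p)$ on $\mathbb T$ have the same expectation up to $o(1)$. The sampling isometry then gives the theorem.

\emph{Proof of \eqref{big}.} Put $\rho=\E|v-\tilde v|$, so that $\E|V_>(x)|\le C\rho$. Let $S$ be a smooth momentum cutoff on the scale $\ell$, equal to one for $|p|\le2\ell$.

The quantity $\E\|(1-S)V_>\tilde\psi_s\|$ is negligible. Indeed, obstacles farther than $L$ from the origin contribute negligibly on the support of $\tilde\psi_s$. For the others, use that $\hat B$ has a negligible tail beyond $\ell$, and that the Fourier transform of $\tilde\psi_s$ has a negligible tail beyond $\ell/2+1$. So we may replace $\psi_s$ by $S\psi_s$.

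The obstacles with $\tilde v=0$ are independent of the others. Therefore $\E\la\tilde\psi_s,|V_>|\tilde\psi_s\ra\le C\rho$. Let $\check S$ be the convolution kernel of $S$. By stationarity and Plancherel's theorem,
\[
\E\la S\psi_s,|V_>|S\psi_s\ra=\E\,|V_>(0)|\int|\la e^{isH^{\rm c}}\check S,\psi_0(\cdot+x)\ra|^2dx\le C\rho\|\hat\psi_0\|_\infty^2\|\check S\|^2\prec\rho .
\]
By the Schwarz inequality, the integral in \eqref{big} is $O_\prec(t\lambda\rho)$ plus a negligible term. In case (b), $\rho$ is negligible. In case (a), \eqref{charges} gives $\rho\le C\lambda^{(1-2b)(q-1)}$. Then $t\lambda\rho\le C\lambda^{q-q'-2b(q-1)}\le C\Lambda^2$ by the choice of $b$.
\end{proof}

\end{document}
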